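\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\pslr{\mathrm{PSL}(2,\mathbb{R})}
\def\pslc{\mathrm{PSL}(2,\mathbb{C})}
\def\slc{\mathrm{SL}(2,\mathbb{C})}
\def\HH{\mathbb{H}^3}
\def\CC{\mathbb{C}}
\def\QF{\mathcal{QF}}
\def\AH{\mathcal{AH}}
\def\SD{\mathcal{SD}}
\def\DD{\mathcal{DD}}
\def\T{\mathcal{T}(\Sigma)}
\def\F{\mathfrak{F}}
\def\U{\mathcal{U}}
\def\E{\mathcal{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\MCG}{MCG}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{The boundary of quasi-Fuchsian space has measure zero}}
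\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mapping class group action on the $\pslc$-character variety of type-preserving representations of a closed or punctured surface. The complex form of Goldman's conjecture predicts that the action is ergodic on the complement of the quasi-Fuchsian space. This can only hold if the boundary of the quasi-Fuchsian space, a closed invariant set, has measure zero. We prove that it does. Consequently, almost every representation is either quasi-Fuchsian or has dense image, and almost every Bers slice has boundary of measure zero. For the once-punctured torus and the four-punctured sphere, the boundary of every Bers slice has area zero.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec_intro}

Let $\Sigma=\Sigma_{g,p}$ be a connected oriented surface of genus $g$ with $p\geqslant 0$ punctures, such that $\xi:=3g-3+p\geqslant 1$, and let $\pi$ be its fundamental group. A representation of $\pi$ into $\pslr$ or $\pslc$ is \emph{type-preserving} if the loops around the punctures have parabolic images. The mapping class group $\MCG(\Sigma)$ acts on the conjugacy classes of such representations, and it preserves the measure defined by Goldman's symplectic form \cite{goldman_form}.

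For closed surfaces and $\pslr$, the action is properly discontinuous on the two copies of the Teichm\"uller space, and Goldman \cite{goldman_survey} conjectured that it is ergodic on each of the other components. Bowditch \cite{Bowditch} asked whether a non-elementary representation that sends all simple closed curves to hyperbolic elements must be Fuchsian. March\'e and Wolff \cite{MW} reduced the conjecture to this question, with one exceptional component in genus two. Joshi and Ryu \cite{JR} carried out this reduction for most components of type-preserving representations in genus at least two. Recently, Lin \cite{Lin} proved ergodicity for closed surfaces of genus at least three in Euler class zero, and Wan \cite{Wan} proved it for small non-zero Euler classes. In the real case the Fuchsian representations form entire components, so the region where the action is proper does not touch the regions where it should be ergodic.
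\smallskip

For $\pslc$ the two regions do touch. Let $\QF(\Sigma)$ be the space of conjugacy classes of quasi-Fuchsian representations, and let $\mathcal X(\Sigma)$ be its Zariski closure in the $\pslc$-character variety. This is an irreducible variety of dimension $2\xi$, in which $\QF(\Sigma)$ is open. Let $\AH(\Sigma)\subset\mathcal X(\Sigma)$ be the closed set of discrete and faithful representations. By the density theorem \cite{BCM}, every discrete and faithful type-preserving representation is a limit of quasi-Fuchsian ones, so that
$$\partial\QF(\Sigma)=\AH(\Sigma)\setminus\QF(\Sigma).$$
The mapping class group acts properly discontinuously on $\QF(\Sigma)$. The complex form of Goldman's conjecture predicts that it acts ergodically on the complement; see \cite{goldman_survey, canary_survey} for closed surfaces and \cite{Bowditch} for the dynamics on the once-punctured torus.

The complement of $\AH(\Sigma)$ is a non-empty invariant open set. Hence the conjecture requires the invariant set $\partial\QF(\Sigma)$ to have measure zero. This set is complicated. Already for the once-punctured torus, $\AH(\Sigma)$ is not locally connected \cite{Bromberg}. Souto and Storm \cite{SS} studied the topological dynamics on $\partial\QF(\Sigma)$ for closed surfaces. As far as we know, its measure had not been determined for any surface. Our main result determines it for all of them.

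\begin{theorem}\label{mainresult}
Let $\Sigma=\Sigma_{g,p}$ with $3g-3+p\geqslant 1$. Then $\AH(\Sigma)\setminus\QF(\Sigma)$ has measure zero in $\mathcal X(\Sigma)$.
\end{theorem}

Here measure zero refers to the Lebesgue measure class on the smooth locus, which is the class of the Goldman measure. The Ahlfors measure conjecture, now a theorem, concerns the area of the limit set of a single Kleinian group. Theorem \ref{mainresult} is the corresponding statement in the parameter space of surface groups. Its counterpart for quadratic polynomials, that the boundary of the Mandelbrot set has area zero, is a well-known problem.

\begin{corollary}\label{cor_dense}
Almost every representation in $\mathcal X(\Sigma)$ is quasi-Fuchsian or has dense image in $\pslc$.
\end{corollary}

For a Riemann surface $Y$ in the Teichm\"uller space $\T$, the Bers slice $\mathcal B_Y$ is the bounded domain in $\CC^\xi$ formed by the Schwarzian derivatives of the quasi-Fuchsian groups whose bottom conformal boundary is $Y$ \cite{Bers}. It is a model of the Teichm\"uller space.

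\begin{corollary}\label{cor_bers}
For almost every $Y\in\T$, the Bers boundary $\partial\mathcal B_Y$ has Lebesgue measure zero. If $\Sigma=\Sigma_{1,1}$ or $\Sigma_{0,4}$, this holds for every $Y$.
\end{corollary}

\begin{remark}
We do not prove ergodicity on the complement of $\AH(\Sigma)$. Theorem \ref{mainresult} settles the part of the complex conjecture that concerns discrete representations, and leaves the representations with dense image. For $\xi\geqslant 2$ we do not know whether Corollary \ref{cor_bers} holds for every $Y$.
\end{remark}

\begin{remark}
The proof draws on several earlier ideas. The link between the rigidity of a doubly degenerate manifold and the hyperbolicity of the mapping class group action is due to McMullen \cite{McMullen} and Kapovich \cite{Kapovich}, and $L^2$ methods were used for this rigidity by Brock and Bromberg \cite{BB}. The use of density points goes back to the theorem of Bowen and Ruelle on the measure of hyperbolic sets \cite{BR}, and the estimate in Section \ref{sec_disc} is of a type standard in Pesin theory \cite{Pesin}. Here the degenerate manifolds may have arbitrarily short geodesics, and there is no single map to iterate. We deal with both difficulties through the finiteness of the integral in Proposition \ref{finite}, whose proof is modelled on the finiteness of the Weil--Petersson volume of the moduli space.
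\end{remark}

Section \ref{sec_prelim} collects the background. In Section \ref{sec_outline} we state Propositions \ref{finite}, \ref{return}, \ref{exponent} and \ref{disc}, and deduce Theorem \ref{mainresult} and its corollaries from them. The four propositions are proved in Sections \ref{sec_finite}, \ref{sec_return}, \ref{sec_exponent} and \ref{sec_disc}, in this order.

\section{Preliminaries}\label{sec_prelim}

The letter $C$ denotes a positive constant that may change from line to line. The sets and functions that we construct are obtained from Borel data by projections and countable operations, and are Lebesgue measurable.

\subsection{The character variety and the Goldman measure}

Quasi-Fuchsian representations lift to $\slc$, and it is convenient to work with lifts. Let $X$ be the preimage of $\mathcal X(\Sigma)$ in the $\slc$-character variety. The projection $X\to\mathcal X(\Sigma)$ is finite and surjective, and each irreducible component of $X$ contains an open set of lifts of quasi-Fuchsian representations. We embed $X$ in an affine space $\CC^q$ by the traces of finitely many non-trivial elements of $\pi$. Each mapping class then acts as the restriction of a polynomial map of $\CC^q$. We use the same letter for a representation and its character.

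Let $Z\subset X$ be the preimage of $\AH(\Sigma)$. It is closed \cite{Jorgensen} and consists of smooth points. The tangent space at $\rho\in Z$ is the subspace of $H^1(\pi,\Ad\rho)$ of \emph{parabolic} classes, that is, classes that vanish on each peripheral subgroup. We write $\vol$ for the invariant measure defined by Goldman's complex symplectic form \cite{goldman_form, GHJW}.

Let $\ell_\rho(\gamma)$ be the translation length of $\rho(\gamma)$ in $\HH$. Fix a finite generating set $\mathcal S$ of $\pi$, and put
$$r(\rho)=1+\inf_{o\in\HH}\ \max_{s\in\mathcal S}\ \dist\big(o,\rho(s)o\big).$$
The function $r$ is bounded on compact subsets of $Z$, and the norm of $\rho\in\CC^q$ is at most $e^{Cr(\rho)}$.

We need the complex Fenchel--Nielsen coordinates and Wolpert's formula in the following form.

\begin{theorem}[see \cite{goldman_complex}]\label{FN}
Let $\{\gamma_1,\dots,\gamma_\xi\}$ be a pants decomposition of $\Sigma$. Consider the characters for which each $\gamma_i$ is loxodromic and each pair of pants is irreducible. Write $\tr\rho(\gamma_i)=2\cosh(L_i/2)$ with $\operatorname{Re}L_i=\ell_\rho(\gamma_i)$ and $|\operatorname{Im}L_i|\leqslant 2\pi$. The characters with given $L_1,\dots,L_\xi$ and given peripheral traces form one orbit of the complex twist flows along the $\gamma_i$. In terms of the $L_i$ and the twist parameters $\tau_i\in\CC/4\pi\sqrt{-1}\,\mathbb Z$, the measure $\vol$ is locally a constant multiple of the Lebesgue measure.
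\end{theorem}

We fix a torsion-free subgroup $\Gamma$ of finite index in $\MCG(\Sigma)$. It acts freely on $\T$. Hence the fixed points of a non-trivial element of $\Gamma$ form a proper algebraic subset of each component of $X$. The same is true of the characters for which a given non-peripheral element has trace $\pm2$. Let $Z^*\subset Z$ be the invariant set of characters that have trivial stabilizer in $\Gamma$ and no accidental parabolic element. Then $\vol(Z\setminus Z^*)=0$.

\subsection{Bers regions}

Choose a pants decomposition, with real Fenchel--Nielsen coordinates $(\ell_i,t_i)$ in which a Dehn twist adds $\ell_i$ to $t_i$. The associated \emph{Bers region} is the open subset of $\T$ defined by $\ell_i<\beta$ and $|t_i|<\ell_i$ for all $i$, where $\beta$ is a fixed number larger than the Bers constant of $\Sigma$. We call the curves of the decomposition the \emph{cuffs}. Bers regions provide a rough fundamental domain.

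\begin{theorem}[{\cite{Keen}; see also \cite[Section 6.6]{Buser}}]\label{rough}
There is a finite union $\F=\F_1\cup\dots\cup\F_{k_0}$ of Bers regions whose $\Gamma$-translates cover $\T$. The set $F_0=\{\varphi\in\Gamma\mid\varphi\F\cap\F\neq\emptyset\}$ is finite.
\end{theorem}

For $\sigma\in\T$, let $\Sigma_\sigma$ be the hyperbolic surface with the cusp neighbourhoods bounded by horocycles of length $1$ removed. If $\sigma\in\F_k$, then $\Sigma_\sigma$ is the union of the standard collars of the cuffs and of one \emph{piece} of uniformly bounded diameter in each pair of pants. Fix generators $a_k,b_k\in\pi$ of the fundamental group of one of these pairs of pants. By the collar lemma, there is a constant $C_1$ such that the following hold for all $k$ and all $\sigma\in\F_k$.
\begin{enumerate}[(B1)]
\item Each point of a collar lies on a loop of length at most $C_1$ freely homotopic to its cuff. Each point of a piece lies on such a loop for every adjacent cuff.
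\item Some point of the universal cover, lying over $\Sigma_\sigma$, is moved at most $C_1$ by both $a_k$ and $b_k$.
\item If all cuffs have length at least $\epsilon$, then some point of the universal cover, lying over $\Sigma_\sigma$, is moved at most $C_1\log(2+1/\epsilon)$ by every element of $\mathcal S$.
\end{enumerate}

\subsection{Ends of hyperbolic 3-manifolds}

For $\rho\in Z^*$, let $M=\HH/\rho(\pi)$. This manifold is the same for all points of the orbit $\Gamma\rho$. Let $M^0$ be obtained from $M$ by removing a cusp neighbourhood for each puncture. By the Margulis lemma, we can choose these at a fixed depth so that any element moving a point of one of the corresponding horoballs by at most $C_1$ stabilizes that horoball. Distances in $M^0$ are measured in its path metric.

We say that $\sigma\in\T$ \emph{dominates} $\rho$ if there is a $\rho$-equivariant $1$-Lipschitz map from the universal cover of $(\Sigma,\sigma)$ to $\HH$. Such a map descends to $f:\Sigma\to M$, and we call the compact connected set $f(\Sigma_\sigma)$ a \emph{$\sigma$-surface}. If $\sigma$ dominates $\rho$ and $\varphi\in\Gamma$, then $\varphi\sigma$ dominates $\varphi\rho$, with the same surface. When $\varphi\sigma\in\F$, we say that the surface has \emph{type} $\varphi\rho$. Every surface has at least one type, and it lies in $M^0$ by (B1).

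\begin{theorem}[\cite{Thurston, Bonahon, canary_cover}]\label{ends}
Let $\rho\in Z^*$. The manifold $M^0$ has two ends, labelled $+$ and $-$ by the orientations. Each end is either geometrically finite, in which case its conformal boundary defines a point of $\T$, or degenerate. Both ends are geometrically finite if and only if $\rho$ is quasi-Fuchsian. Moreover:
\begin{enumerate}[(1)]
\item Every neighbourhood of a degenerate end contains a $\sigma$-surface for some $\sigma\in\T$.
\item Suppose that both ends are degenerate, and let $U^\pm$ be neighbourhoods of them. Then there are a path $\{\sigma_t\}_{t\in[0,1]}$ in $\T$ and a continuous family of $\sigma_t$-surfaces $S_t$, with $S_0\subset U^-$ and $S_1\subset U^+$.
\end{enumerate}
\end{theorem}

Part (2) is Canary's interpolation by simplicial hyperbolic surfaces. These have curvature at most $-1$, so by the Ahlfors lemma they are $1$-Lipschitz images of the hyperbolic metrics in their conformal classes.

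We denote by $\SD$ and $\DD$ the subsets of $Z^*$ with exactly one and with two degenerate ends, respectively.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{diam}
There is a constant $C$ with the following property. Suppose that $a,b\in\slc$ freely generate a discrete group, and that both move each of two points $o,o'\in\HH$ by at most $R$. Then $\dist(o,o')\leqslant 4R+C$.
\end{lemma}
\begin{proof}
Let $D=\dist(o,o')\geqslant R$. In the upper half-space, place $o$ and $o'$ on the vertical axis at heights $e^{\pm D/2}$. The diagonal entries of $a$ and $b$ then have modulus at most $e^{R/2}$, and the off-diagonal entries at most $e^{(R-D)/2}$. Therefore $[a,b]$ and $[a^{-1},b]$ are within $Ce^{2R-D/2}$ of the identity. They generate a discrete non-elementary group, so J\o rgensen's inequality \cite{Jorgensen} bounds $2R-D/2$ from below.
\end{proof}

Define the set
$$\U=\{\rho\in Z^*\mid \rho\text{ is dominated by some }\sigma\in\F\}.$$
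For $\rho\in\U$ and $1\leqslant k\leqslant k_0$, consider the points of $\HH$ moved at most $C_1$ by both $\rho(a_k)$ and $\rho(b_k)$. Let $Q(\rho)\subset M$ be the union over $k$ of the projections of these sets.

\begin{lemma}\label{surfaces}
There is a constant $C_2$ such that the following hold for $\rho\in Z^*$.
\begin{enumerate}[(1)]
\item If $\rho\in\U$, then $Q(\rho)$ is a union of at most $k_0$ compact connected subsets of $M^0$ of diameter at most $C_2$, and it meets every surface of type $\rho$.
\item For each compact set $K\subset M$, only finitely many points of $\Gamma\rho$ are types of surfaces that meet $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each of the sets defining $Q(\rho)$ is closed and convex, and has bounded diameter by Lemma \ref{diam}. It avoids the removed horoballs because $a_k$ and $b_k$ do not commute. Together with (B2), this proves (1).

For (2), consider a surface of type $\rho'$ that meets $K$. Only finitely many conjugacy classes are represented by loops of length at most $C_1$ meeting $K$, and the non-peripheral ones have positive translation length. Suppose that the image of a piece or of a collar meets $K$. By (B1), the corresponding cuffs have $\sigma$-length bounded below in terms of $K$, so their collars have bounded width. The images of the neighbouring pieces and collars thus lie in a larger compact set depending only on $K$. We repeat this argument a bounded number of times. It shows that the whole surface lies in a compact set $K'$ depending only on $K$, and that the lengths of all cuffs are bounded below. By (B3), the elements $\rho'(s)$, $s\in\mathcal S$, move some point over $K'$ a bounded distance. Since $\rho'(\pi)=\rho(\pi)$ is discrete, there are only finitely many possibilities for $\rho'$ up to conjugation.
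\end{proof}

Let $\E\to M$ be the flat bundle with fibre $\mathfrak{sl}(2,\CC)$ and holonomy $\Ad\rho$. Each point of $\HH$ determines a Hermitian metric on $\mathfrak{sl}(2,\CC)$, and these give a metric on $\E$.

\begin{lemma}\label{vanishing}
If $\alpha$ is a smooth, closed, compactly supported $\E$-valued $2$-form on $M$, then $\alpha=d\eta$ for a smooth square-integrable $1$-form $\eta$.
\end{lemma}
\begin{proof}
By the Weitzenb\"ock formula of Matsushima and Murakami \cite{MM}, there is $c>0$ such that the Hodge Laplacian satisfies $(\Delta\zeta,\zeta)\geqslant c\|\zeta\|^2$ for all compactly supported $\E$-valued forms $\zeta$ of degree $1$ or $2$; see \cite[Section 2]{MFP}. As $M$ is complete, $\Delta$ has a bounded inverse on square-integrable $2$-forms. Write $\alpha=d\delta\zeta+\delta d\zeta$ with $\zeta=\Delta^{-1}\alpha$. The form $\delta d\zeta$ is orthogonal to the closed forms $\alpha$ and $d\delta\zeta$, so it vanishes. Take $\eta=\delta\zeta$.
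\end{proof}

\begin{lemma}[\cite{Kesten}]\label{kesten}
Let $T$ preserve a finite measure and let $u$ be an integrable function. If $\sum_{j<n}u(T^jx)\to-\infty$ for almost every $x$, then $\lim_n\frac1n\sum_{j<n}u(T^jx)<0$ for almost every $x$.
\end{lemma}

\section{Outline of the proof of Theorem \ref{mainresult}}\label{sec_outline}

We have to show that $\SD$ and $\DD$ have measure zero. The starting point is that $\U$ has finite volume, although it is not bounded.

\begin{proposition}\label{finite}
We have $\int_{\U}r\,d\vol<\infty$. In particular, $\vol(\U)<\infty$.
\end{proposition}

\begin{lemma}\label{transversal}
A measurable set $A\subset\SD\cup\DD$ that meets each $\Gamma$-orbit at most once has measure zero.
\end{lemma}
\begin{proof}
Let $\rho\in A$. By Theorem \ref{ends}(1), there are surfaces that leave every compact subset of $M$. By Lemma \ref{surfaces}(1), they have infinitely many different types. So $\varphi\rho\in\U$ for infinitely many $\varphi\in\Gamma$. On the other hand, the translates of $A$ are disjoint, and therefore
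$$\int_A\#\{\varphi\in\Gamma\mid\varphi\rho\in\U\}\,d\vol(\rho)=\sum_{\varphi\in\Gamma}\vol(\varphi A\cap\U)\leqslant\vol(\U)<\infty.$$
Hence $\vol(A)=0$.
\end{proof}

This lemma will dispose of $\SD$. For $\DD$ we argue by contradiction. If it has positive measure, then moving towards the $+$ end of $M^0$ defines a dynamical system with finite invariant measure. In the next statement, a \emph{chart} is an open subset of the smooth locus of $X$ identified with the ball $B(0,3)\subset\CC^{2\xi}$. Balls and norms refer to this identification.

\begin{proposition}\label{return}
Suppose that $\vol(\DD)>0$. Then there are a chart, a set $A\subset\DD\cap\U\cap B(0,1)$ of positive measure, a measurable bijection $T:A\to A$ of the form $Tx=\varphi_x x$ with $\varphi_x\in\Gamma$, and a function $N:A\to[1,\infty)$ with $\log N$ integrable, such that for every $x\in A$:
\begin{enumerate}[(1)]
\item $\varphi_x$ maps $B(x,1/N(x))$ into $B(Tx,1)$, and $\varphi_x^{-1}$ maps $B(Tx,1/N(x))$ into $B(x,1)$;
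\item the sets $Q(T^nx)$ exit the $\pm$ end of $M^0$ as $n\to\pm\infty$.
\end{enumerate}
\end{proposition}

The map $T$ preserves $\vol$, since it is a bijection that is piecewise given by elements of $\Gamma$. Write $DT(x)$ for the derivative of $\varphi_x$ at $x$, and $DT^n(x)$ for the associated cocycle. By (1) and the Cauchy estimates, $\|DT(x)^{\pm1}\|\leqslant N(x)$. Thus the multiplicative ergodic theorem applies, in its two-sided form.

\begin{proposition}\label{exponent}
The largest Lyapunov exponent of $T$ is positive almost everywhere on $A$.
\end{proposition}

\begin{proposition}\label{disc}
For every $K>0$ there is a holomorphic map $u$ from the unit disc to $X$, with image in $Z$, such that $u(0)\in\overline A$ and $|u'(0)|\geqslant K$.
\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{mainresult}}]
Choose a Borel subset of $\T$ that meets each $\Gamma$-orbit exactly once. The points of $\SD$ whose conformal boundary lies in this subset meet each orbit in $\SD$ exactly once. They form a null set by Lemma \ref{transversal}, so $\vol(\SD)=0$.

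Suppose that $\vol(\DD)>0$, and let $u$ be a disc as in Proposition \ref{disc}. A discrete and faithful representation of $\pi$ has no elliptic element in its image. Hence each of the $q$ trace coordinates of $u$ omits the values $0$ and $1$. Their values at the origin are bounded because $\overline A$ is compact. By Landau's theorem, so are their derivatives at the origin. This bounds $|u'(0)|$ independently of $K$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor_dense}}]
The unfaithful representations lie in countably many proper subvarieties of $\mathcal X(\Sigma)$. If the image of a representation is neither discrete nor dense, then it is elementary or preserves a plane. In that case the representation is reducible, or sends some element to a matrix of trace zero, or has only real squared traces. Each of these conditions defines a null set. So almost every representation lies in $\AH(\Sigma)$ or has dense image, and Theorem \ref{mainresult} applies.
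\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor_bers}}]
Let $\mathcal Q\to\T$ be the bundle of integrable holomorphic quadratic differentials, so that $\mathcal B_Y$ is an open subset of the fibre over $Y$. The holonomy map $\mathcal Q\to\mathcal X(\Sigma)$ is holomorphic, both spaces have dimension $2\xi$, and the map is injective on the open set $\bigcup_Y\mathcal B_Y$. It is therefore a local biholomorphism outside a proper analytic subset, and the preimage of a null set is null. Each $\partial\mathcal B_Y$ is mapped into $\AH(\Sigma)\setminus\QF(\Sigma)$ \cite{Bers}. The first assertion follows from Theorem \ref{mainresult} and Fubini's theorem.

If $\xi=1$, then $\T$ is a disc and $\mathcal Q\cong\T\times\CC$. Varying $Y$ while fixing the top conformal boundary gives a holomorphic motion of $\mathcal B_Y$ in $\CC$. By the $\lambda$-lemma \cite{Slodkowski}, any two Bers slices are related by a quasiconformal homeomorphism of $\CC$. Such homeomorphisms preserve null sets.
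\end{proof}

\section{The set $\U$ has finite volume}\label{sec_finite}

\begin{proof}[Proof of Proposition \ref{finite}]
It suffices to treat the set $\U_k$ of $\rho\in Z^*$ that are dominated by some $\sigma\in\F_k$ and have given peripheral traces. We use the coordinates $(L,\tau)$ of Theorem \ref{FN} for the cuffs $\gamma_1,\dots,\gamma_\xi$ of $\F_k$. Put
$$\epsilon(L)=\min_i\operatorname{Re}L_i\qquad\text{and}\qquad R(L)=\log\big(2+1/\epsilon(L)\big).$$
If $\sigma\in\F_k$ dominates $\rho$, then $0<\operatorname{Re}L_i\leqslant\ell_\sigma(\gamma_i)<\beta$. In particular all cuffs have $\sigma$-length at least $\epsilon(L)$, and (B3) gives
\begin{equation}\label{rbound}
r(\rho)\leqslant C\,R(L)\qquad\text{for all }\rho\in\U_k.
\end{equation}

We claim that if $\rho,\rho'\in\U_k$ have the same $L$, then the real parts of their twist parameters differ by at most $CR(L)$. Fix $i$, and let $H_1,H_2\subset\pi$ be the stabilizers of two lifts of pairs of pants that are adjacent along a lift of $\gamma_i$. After a conjugation we have $\rho'=\rho$ on $H_1$ and $\rho'=h\rho h^{-1}$ on $H_2$. Here $h$ preserves the axis of the common cuff and has translation length $|\operatorname{Re}(\tau_i'-\tau_i)|$.

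By \eqref{rbound}, there are points $o$ and $o'$ that are moved at most $CR(L)$ by fixed generating pairs of $H_1$ and $H_2$, under $\rho$ and $\rho'$ respectively. Lemma \ref{diam} applied to $\rho(H_1)$ gives $\dist(o,o')\leqslant CR(L)$. Applied to $\rho(H_2)$, it gives $\dist(o,h^{-1}o')\leqslant CR(L)$. So $h$ moves $o'$ by at most $CR(L)$, which proves the claim.

The imaginary parts of the twist parameters range over circles of fixed length. Thus the part of $\U_k$ lying over $L$ has measure at most $CR(L)^\xi$ in the variables $\tau$. By Theorem \ref{FN} and \eqref{rbound},
$$\int_{\U_k}r\,d\vol\leqslant C\int R(L)^{\xi+1}\,dL,$$
where the last integral is over the region $0<\operatorname{Re}L_i<\beta$, $|\operatorname{Im}L_i|\leqslant2\pi$. It is finite, since every power of the logarithm is integrable at $0$.
\end{proof}

\section{An integrable return map on $\DD$}\label{sec_return}

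In this section we prove Proposition \ref{return}. We assume that $\vol(\DD)>0$. Every orbit in $\DD$ meets $\U$, so $\vol(\DD\cap\U)>0$.

\subsection{Construction of the map}

For $x\in\DD\cap\U$, choose measurably a compact connected set $D(x)\subset M^0$ that contains $Q(x)$ and whose complement has exactly two components $M^\pm(x)$, which are neighbourhoods of the $\pm$ ends. For example, take a large enough neighbourhood of $Q(x)$ together with its bounded complementary components.

Choose $R>0$ and a set $A\subset\DD\cap\U$ of positive measure on which $D(x)$ has diameter at most $R$. By Lemma \ref{surfaces}(2), the set
$$\{\varphi\in\Gamma\mid\text{some surface of type }\varphi x\text{ meets the closed }(R+C_2)\text{-neighbourhood of }D(x)\}$$
is finite. After shrinking $A$, we may assume that it equals a fixed finite set $F_1$ for all $x\in A$. Next, we intersect $A$ with a small neighbourhood of one of its density points in $A$. This point has trivial stabilizer. So we can arrange that $A$ lies in the unit ball of a chart, and that $\varphi A\cap A=\emptyset$ for all $\varphi\in F_1\setminus\{1\}$.

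Let $x$ and $x'=\varphi x$ be distinct points of $A$. A surface of type $x'$ meets $Q(x')\subset D(x')$, and $\varphi\notin F_1$. Therefore
\begin{equation}\label{apart}
\dist\big(D(x),D(x')\big)>C_2.
\end{equation}
In particular $D(x')$ lies in $M^+(x)$ or in $M^-(x)$. We write $x<x'$ in the first case. Since the sets $D(\cdot)$ are disjoint and connected and separate the two ends, this is a total order on $\Gamma x\cap A$.

By Lemma \ref{surfaces}, only finitely many of the sets $D(x')$, $x'\in\Gamma x\cap A$, meet a given compact set. So $\Gamma x\cap A$ is ordered like an interval of $\mathbb Z$. The points of $A$ that are first in their orbit form a null set by Lemma \ref{transversal}, and so do those that are last. We remove their orbits from $A$. Then each $\Gamma x\cap A$ is ordered like $\mathbb Z$, and we define $Tx=\varphi_xx$ to be the successor of $x$. This is a measurable bijection of $A$, and it satisfies Condition (2) of Proposition \ref{return}.

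\subsection{The cost of a return}

For $x\in A$, let $W(x)=M^+(x)\cap M^-(Tx)$ be the region between $D(x)$ and $D(Tx)$. Define
$$\mathcal W(x)=\{y\in\Gamma x\cap\U\mid Q(y)\cap W(x)\neq\emptyset\},\qquad c(x)=\sum_{y\in\mathcal W(x)}r(y).$$

\begin{lemma}\label{cost}
The function $c$ is integrable on $A$.
\end{lemma}
\begin{proof}
By \eqref{apart}, a connected subset of $M^0$ of diameter at most $C_2$ meets at most two of the regions $W(T^nx)$. By Lemma \ref{surfaces}(1), each $y\in\U$ therefore belongs to $\mathcal W(x)$ for at most $2k_0$ points $x\in A$. Substituting $y=\varphi x$ and using the invariance of $\vol$, we obtain
\begin{align*}
\int_Ac\,d\vol
&=\sum_{\varphi\in\Gamma}\int_A\mathbf 1\big[\varphi x\in\mathcal W(x)\big]\,r(\varphi x)\,d\vol(x)\\
&=\int_{\U}r(y)\,\#\{x\in A\mid y\in\mathcal W(x)\}\,d\vol(y)\ \leqslant\ 2k_0\int_{\U}r\,d\vol.
\end{align*}
This is finite by Proposition \ref{finite}.
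\end{proof}

\begin{lemma}\label{chain}
For each $x\in A$ there are distinct points $y_0,\dots,y_m\in\Gamma x$ such that $y_0\in F_1x$, $y_m\in F_1Tx$, $y_{i+1}\in F_0y_i$ for $0\leqslant i<m$, and $y_i\in\mathcal W(x)$ for $0<i<m$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{ends}(2) to $x$, with $U^-=M^-(x)$ and $U^+=M^+(Tx)$. Let $t_1$ be the first time at which $S_t$ meets $D(Tx)$. As $D(Tx)\subset M^+(x)$, the surface $S_t$ meets $D(x)$ at some time $t\leqslant t_1$. Let $t_0$ be the last such time. By connectedness, $S_t\subset W(x)$ for $t_0<t<t_1$.

The relatively open sets $I_\varphi=\{t\in[t_0,t_1]\mid\varphi\sigma_t\in\F\}$, $\varphi\in\Gamma$, cover $[t_0,t_1]$. Choose a shortest sequence $I_{\varphi_0},\dots,I_{\varphi_m}$ in which consecutive sets intersect, with $t_0\in I_{\varphi_0}$ and $t_1\in I_{\varphi_m}$. Put $y_i=\varphi_ix$. These points are distinct, and $\varphi_{i+1}\varphi_i^{-1}\in F_0$ by the definition of $F_0$.

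For $t\in I_{\varphi_i}$, the surface $S_t$ has type $y_i$. Taking $t=t_0$ and $t=t_1$ shows that $y_0\in F_1x$ and $y_m\in F_1Tx$. If $0<i<m$, then $I_{\varphi_i}$ contains a time $t\in(t_0,t_1)$. The surface $S_t$ lies in $W(x)$ and meets $Q(y_i)$, so $y_i\in\mathcal W(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{return}]
It remains to construct $N$. The finitely many elements of $F_0\cup F_1$ and their inverses act by polynomial maps of $\CC^q$. Hence each of them is $e^{Cr(y)}$-Lipschitz on the unit ball of $\CC^q$ centred at any $y\in Z$.

By Lemma \ref{chain} and the triviality of stabilizers, $\varphi_x$ is a product of such elements that moves $x$ successively to $y_0,\dots,y_m$ and then to $Tx$. The function $r$ is bounded on $A\cup F_1A$. So the sum of $r$ over the points $x,y_0,\dots,y_m,Tx$ is at most $C+c(x)$. It follows that $\varphi_x$ is $e^{C(1+c(x))}$-Lipschitz on the ball of radius $e^{-C(1+c(x))}$ about $x$ in $\CC^q$. The same holds for $\varphi_x^{-1}$ at $Tx$.

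Near $\overline A$, the variety $X$ is smooth, and distances in the chart are comparable to those in $\CC^q$. Thus Condition (1) holds with $N(x)=e^{C(1+c(x))}$ for a larger constant $C$. By Lemma \ref{cost}, $\log N$ is integrable.
\end{proof}

\section{The return map has a positive Lyapunov exponent}\label{sec_exponent}

In this section we prove Proposition \ref{exponent}. For $x\in A$, define the subspaces
$$H^\pm(x)=\{v\in T_xX\mid DT^n(x)v\to0\text{ as }n\to\pm\infty\}.$$
We identify the tangent spaces at all points of $\Gamma x$ with the space of parabolic classes in $H^1(M,\E)$. Under this identification the derivatives of the elements of $\Gamma$ are the identity, and only the norms change.

\begin{lemma}\label{norm}
There are constants $R_0$ and $C$ with the following property. Let $x\in A$, and let $B\subset M$ be the ball of radius $R_0$ about a point of $Q(x)$. If $v\in T_xX$ is represented by a closed $\E$-valued $1$-form $\omega$, then $|v|\leqslant C\|\omega\|_{L^2(B)}$.
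\end{lemma}
\begin{proof}
Write $\rho$ for a representation with character $x$. Let $o\in\HH$ lie over the centre of $B$, in one of the convex sets that define $Q(x)$. Since $r$ is bounded on $A$, Lemma \ref{diam} shows that the elements of $\rho(\mathcal S)$ move $o$ a bounded distance, say at most $R_0-1$. Let $\widetilde B$ be the ball of radius $R_0$ about $o$. Two non-commuting elements move $o$ at most $C_1$. By the Margulis lemma, the injectivity radius at the centre of $B$ is therefore bounded below, and $\widetilde B\to B$ has bounded multiplicity.

The lift of $\omega$ equals $dw$ for a function $w:\HH\to\mathfrak{sl}(2,\CC)$, which we normalize to have mean zero on $\widetilde B$. Over $\widetilde B$, the metric of $\E$ is comparable to the constant metric determined by $o$. The Poincar\'e inequality gives $\|w\|_{L^2(\widetilde B)}\leqslant C\|\omega\|_{L^2(B)}$.

The class $v$ is represented by the cocycle $z(\gamma)=w\circ\rho(\gamma)-\Ad\rho(\gamma)\,w$, where the right side is a constant function. Averaging it over the unit ball about $o$ gives $|z(s)|\leqslant C\|\omega\|_{L^2(B)}$ for $s\in\mathcal S$, in the metric determined by $o$. This bounds the derivatives of the trace coordinates in the direction $v$.
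\end{proof}

\begin{lemma}\label{splitting}
For every $x\in A$ we have $T_xX=H^+(x)+H^-(x)$.
\end{lemma}
\begin{proof}
Let $v\in T_xX$. As $v$ is parabolic, it is represented by a closed form $\omega$ supported in $M^0$. Let $h$ be a smooth function on $M$ whose restriction to $M^0$ equals $0$ near the $-$ end and $1$ near the $+$ end. The $2$-form $d(h\omega)=dh\wedge\omega$ has compact support. By Lemma \ref{vanishing}, it equals $d\eta$ for a square-integrable form $\eta$. The forms
$$\omega^+=(1-h)\omega+\eta\qquad\text{and}\qquad\omega^-=h\omega-\eta$$
are closed, and their sum is $\omega$. The form $\omega^\pm$ equals $\pm\eta$ on the cusp neighbourhoods and near the $\pm$ end of $M^0$.

We check that the class $v^\pm$ of $\omega^\pm$ is parabolic. Over a cusp neighbourhood, $\E$ has a flat section $\nu$ given by the logarithm of the parabolic holonomy. The restriction of $v^\pm$ to the cusp vanishes if and only if the closed scalar form obtained by pairing $\omega^\pm$ with $\nu$, using the Killing form, has period zero around the cusp. At depth $t$, both the norm of $\nu$ and the length of the horocyclic loops are $O(e^{-t})$. If the period were non-zero, the Cauchy--Schwarz inequality would show that the integral of $|\omega^\pm|^2$ along each of these loops is at least a constant times $e^{3t}$. A strip of unit width at depth $0$ has width $e^{-t}$ at depth $t$, so this contradicts the square-integrability of $\eta$. Thus $v=v^++v^-$ with $v^\pm\in T_xX$.

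Let $B_n\subset M$ be a ball of radius $R_0$ about a point of $Q(T^nx)$. A path of length at most $R_0$ with endpoints in $M^0$ can be pushed into $M^0$ keeping its length bounded. So $B_n\cap M^0$ lies within bounded distance of $Q(T^nx)$ in $M^0$. By Proposition \ref{return}(2), we have $\omega^+=\eta$ on $B_n$ for all large $n$, and $B_n$ leaves every compact subset of $M$. Lemma \ref{norm}, applied at $T^nx$, gives
$$|DT^n(x)v^+|\leqslant C\|\eta\|_{L^2(B_n)}\longrightarrow0\qquad\text{as }n\to+\infty.$$
So $v^+\in H^+(x)$. In the same way, $v^-\in H^-(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exponent}]
The spaces $H^\pm(x)$ form measurable invariant families. Consider the invariant set on which $H^+(x)\neq0$, and put $u(x)=\log|\det(DT(x)|_{H^+(x)})|$. This function is integrable, and its Birkhoff sums tend to $-\infty$ by the definition of $H^+$. By Lemma \ref{kesten}, $T$ has a negative exponent almost everywhere on this set. On the complement, $H^-(x)\neq0$ by Lemma \ref{splitting}, and the same argument applies to $T^{-1}$. So almost everywhere some exponent of $T$ is non-zero.

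The group $\Gamma$ preserves $\vol$, whose density in the chart is bounded above and below on $A$. Hence the sum of the exponents is zero, and the largest one is positive.
\end{proof}

\section{Density points give large holomorphic discs in $Z$}\label{sec_disc}

In this section we prove Proposition \ref{disc}. We take a small disc in a complex line that lies almost entirely in $Z$, and iterate it until it has a definite size. All points of the disc are moved by the mapping classes attached to its centre. This is legitimate because $Z$ is invariant under the whole group $\Gamma$.

\begin{proof}[Proof of Proposition \ref{disc}]
By Proposition \ref{exponent}, after passing to an invariant subset of positive measure we may assume that there is $\lambda>0$ such that the largest exponent lies in $(\lambda-\epsilon,\lambda+\epsilon)$ throughout $A$, where $\epsilon=\lambda/10$. Let $V(x)$ be the Oseledets subspace of the largest exponent, and let $V'(x)$ be the sum of the other Oseledets subspaces.
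\smallskip

\emph{Step 1: Choice of constants.} For almost every $y\in A$ there is a finite constant $\kappa=\kappa(y)\geqslant1$ such that, for all $m,k\geqslant0$ and $w\in V(y)$,
\begin{align}
N(T^{-m}y)&\leqslant\kappa\,e^{\epsilon m},\label{P1}\\
\|DT^k(T^{-m}y)\|&\leqslant\kappa\,e^{\epsilon m}e^{(\lambda+\epsilon)k},\label{P2}\\
|DT^{-m}(y)w|&\leqslant\kappa\,e^{-(\lambda-\epsilon)m}|w|.\label{P3}
\end{align}
Indeed, \eqref{P1} follows from the integrability of $\log N$, and \eqref{P3} from the multiplicative ergodic theorem. For \eqref{P2}, put $G(x)=\sup_{k\geqslant 0}\|DT^k(x)\|e^{-(\lambda+\epsilon)k}$. This is finite almost everywhere, and $|\log G\circ T-\log G|\leqslant\log N+\lambda+\epsilon$. By the ergodic theorem, $\frac1m\log G(T^{-m}y)$ converges almost everywhere, and by recurrence the limit is $0$.

Fix $\kappa$ such that these inequalities hold on a set $A_1$ of positive measure. Let $\delta>0$ be a small number, depending only on $\kappa$ and $\lambda$, to be determined in Step 3.

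The vectors of $V(y)$ grow exponentially, and $\Gamma$ is countable. So, given $K$, there are an integer $l$, an element $\psi\in\Gamma$ and a set $A_2\subset A_1$ of positive measure such that $T^ly=\psi y$ and
\begin{equation}\label{psi}
|D\psi(y)w|\geqslant(K/\delta)\,|w|\qquad\text{for all }y\in A_2\text{ and }w\in V(y).
\end{equation}

\emph{Step 2: Choice of a line.} Each $V'(x)$ is a proper subspace. By Fubini's theorem, there is a vector $v\in\CC^{2\xi}$ with $v\notin V'(x)$ for almost every $x\in A_2$. By Fubini's theorem and the Lebesgue density theorem in the plane, almost every $x\in A_2$ is a density point of $Z\cap(x+\CC v)$ in the line $x+\CC v$. Fix an Oseledets regular point $x\in A_2$ that has both properties and satisfies $T^nx\in A_2$ for infinitely many $n>0$. From now on, $n$ denotes a large such return time.

Let $w\neq0$ be the component of $v$ in $V(x)$. Put $x_j=T^jx$, $v_j=DT^j(x)v$ and $w_j=DT^j(x)w$. Then $|v_j-w_j|/|w_j|\to0$, so $|v_j|\leqslant2|w_j|$ for all but finitely many $j$. Set
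$$s_n=\frac{\delta}{|w_n|}\qquad\text{and}\qquad b_j=2\kappa\delta\,e^{-(\lambda-\epsilon)(n-j)}.$$
For large $n$ we have
\begin{equation}\label{linear}
s_n|v_j|\leqslant b_j\qquad\text{for }0\leqslant j\leqslant n.
\end{equation}
When $|v_j|\leqslant 2|w_j|$, this is \eqref{P3} at $y=x_n$. For the finitely many remaining $j$, it holds because the growth exponent of $|w_n|$ is larger than $\lambda-\epsilon$.
\smallskip

\emph{Step 3: Control of the non-linear terms.} For $|z|<1$, write
$$\varphi_{x_{j-1}}\cdots\varphi_{x_0}(x+s_nzv)=x_j+s_nzv_j+e_j(z).$$
We show by induction on $j\leqslant n$ that the left side lies in the chart and that $|e_j(z)|\leqslant b_j$. We have $e_0=0$.

Suppose that the claim holds for all $i<j$. By \eqref{linear}, the $i$-th image is then within $2b_i$ of $x_i$. By \eqref{P1}, we have $4N(x_i)b_i\leqslant8\kappa^2\delta$, which is at most $1$ if $\delta$ is small. Proposition \ref{return}(1) now shows that the next image lies in the chart. By the Cauchy estimates,
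$$e_{i+1}=DT(x_i)e_i+q_i,\qquad|q_i|\leqslant2N(x_i)^2(2b_i)^2\leqslant32\,\kappa^4\delta^2e^{-(2\lambda-4\epsilon)(n-i)}.$$
Therefore $e_j=\sum_{i<j}DT^{j-i-1}(x_{i+1})q_i$. Put $m=n-i$ and $m_0=n-j$. Using \eqref{P2}, we get
\begin{align*}
|e_j|&\leqslant32\,\kappa^5\delta^2\sum_{m>m_0}e^{\epsilon m}e^{(\lambda+\epsilon)(m-m_0)}e^{-(2\lambda-4\epsilon)m}\\
&\leqslant32\,\kappa^5\delta^2\,e^{-(\lambda+\epsilon)m_0}\sum_{m\geqslant1}e^{-(\lambda-6\epsilon)m}.
\end{align*}
The last series converges. So $|e_j|\leqslant b_j$ if $\delta$ is small in terms of $\kappa$ and $\lambda$, which completes the induction.
\smallskip

\emph{Step 4: The limit disc.} Let $u_n(z)=\varphi_{x_{n-1}}\cdots\varphi_{x_0}(x+s_nzv)$. By Step 3, $u_n$ maps the unit disc into $B(x_n,4\kappa\delta)$. A subsequence converges locally uniformly to a holomorphic map $u_\infty$ into the chart, with $u_\infty(0)\in\overline A$.

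Since $Z$ is $\Gamma$-invariant, $u_n(z)\in Z$ whenever $x+s_nzv\in Z$. As $s_n\to0$ and $x$ is a density point in its line, the proportion of such $z$ in the unit disc tends to $1$. Hence every point $z$ of the disc is a limit of points $z_n$ with $u_n(z_n)\in Z$. The set $Z$ is closed, so $u_\infty$ takes values in $Z$.

Finally, let $u=\psi\circ u_\infty$. It takes values in $Z$, and $u(0)=\lim\psi x_n\in\overline A$. We have $u_n'(0)=s_nv_n$, while $|s_nw_n|=\delta$ and $s_n|v_n-w_n|\to0$. By \eqref{psi},
$$|u'(0)|=\lim|D\psi(x_n)\,s_nw_n|\geqslant K.\qedhere$$
\end{proof}

\end{document}
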